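\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\hy}{\mathbb{H}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\CAT}{CAT}

\begin{document}
\title[Minimal stretch maps and simple closed geodesics]
{Minimal stretch maps and simple closed geodesics in arbitrary hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thurston proved that the best Lipschitz constant between two hyperbolic
surfaces of finite area is the supremum of the ratios of lengths of simple
closed geodesics. We prove this for maps from any complete hyperbolic manifold,
of any dimension and with no finiteness assumption. The target may be any
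nonelementary action of the fundamental group on a complete $\CAT(-1)$ space.
For $k\ge1$, an equivariant $k$-Lipschitz map exists if and only if no simple
closed geodesic is lengthened by a factor greater than $k$ and no parabolic
element acquires positive length. The range $k\ge 1$ is sharp.

Beyond dimension two, the criterion was known for geometrically finite
manifolds, and it required testing all closed geodesics. If all closed curves
are tested, we prove it for every complete Riemannian manifold of curvature at
least $-1$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

A map cannot lengthen a loop by more than its Lipschitz constant. Each loop
therefore gives a lower bound for the Lipschitz constants in a homotopy class
of maps. One would like to know when these are the only obstructions, and how
few loops need to be examined.

For two hyperbolic structures of finite area on a surface, Thurston
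\cite{Thurston} showed that there are no other obstructions, and that the
simple closed geodesics are enough. His theory has since been approached through
harmonic maps \cite{PW} and through $L^p$ approximation \cite{DU}.

Gu\'eritaud and Kassel \cite[Corollary 1.12]{GK} carried the first of these
assertions to higher dimensions. For a geometrically finite hyperbolic
$n$-orbifold and any representation of its fundamental group in the isometries
of $\hy^n$, the best Lipschitz constant equals the supremum of the ratios of
lengths of all closed geodesics, provided it is finite and exceeds $1$. Their
method adapts to Riemannian targets of curvature at most $-1$, as noted in
\cite{Tholozan}, and to closed negatively curved manifolds under a comparison
of curvatures \cite{DK}. Without such a comparison the equality can fail
\cite{GR,DK}.

These arguments find a compact maximally stretched lamination and approximate
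it by closed geodesics. Geometric finiteness is what keeps the lamination from
escaping to infinity. In dimension two one can exhaust a group by geometrically
finite subgroups, but in higher dimensions even a finitely generated group may
be geometrically infinite. Simplicity raises another difficulty. In dimension
three or more it is not a topological property of a homotopy class, and
removing one crossing from a geodesic may create others. We consider the
following question.

\begin{itemize}
\item For an arbitrary complete hyperbolic manifold, do the simple closed
geodesics determine the best Lipschitz constant in a homotopy class of maps?
\end{itemize}

Let $M$ be a complete connected Riemannian manifold, with universal cover $X$
and fundamental group $\Gamma$. Let $\Gamma$ act by isometries on a complete
$\CAT(-1)$ space $Y$. The action need not be discrete or faithful, but we assume
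that it is \emph{nonelementary}: two elements act as hyperbolic isometries with
no common fixed point at infinity. The main example is the universal cover of a
second hyperbolic manifold, where the equivariant maps $X\to Y$ are the lifts of
the maps in one homotopy class. Put
$$\ell(\gamma)=\inf_{x\in X}d(x,\gamma x),\qquad
\ell_Y(\gamma)=\inf_{y\in Y}d(y,\gamma y).$$
Let $L$ be the infimum of the Lipschitz constants of equivariant maps, and let
$K$ be the least $k\ge0$ such that
\begin{equation}\label{ratio}
\ell_Y(\gamma)\le k\,\ell(\gamma)
\end{equation}
for all $\gamma\in\Gamma$. If $M$ is hyperbolic, let $K_s$ be the least $k\ge0$
such that \eqref{ratio} holds whenever $\gamma$ is parabolic or represents a
simple closed geodesic. Any of these numbers may be infinite, and
$K_s\le K\le L$. (Thurston uses the letters $K$ and $L$ for the logarithms.)

Our main result, Theorem \ref{main}, is that \emph{for every complete hyperbolic
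manifold of dimension $n\ge2$,}
$$\max(1,K_s)=\max(1,K)=\max(1,L),$$
\emph{and an equivariant map with Lipschitz constant at most this number exists
whenever it is finite.} So $K_s=K=L$ as soon as one of the three exceeds $1$.
The equality $\max(1,K)=\max(1,L)$ needs only that $M$ have sectional curvature
at least $-1$ (Theorem \ref{closed}).

The proof of Theorem \ref{closed} uses no lamination. It treats finitely many
orbits at a time, and on these the action is cocompact whatever $M$ may be. The
passage to simple geodesics takes most of the paper. A surgery argument in
\S\ref{first} shows that $K$ is finite if $K_s$ is. In \S\ref{taut} we enlarge
the metric slowly towards infinity, which traps a maximally stretched line in a
ball of some radius $R$. Back in the hyperbolic metric, this gives a family of
geodesics that behaves like a lamination down to a scale $e^{-NR}$, with $N$ as
large as we please. An entropy argument in \S\ref{closing} closes it up before
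that scale is reached, and \S\ref{uncrossing} removes the remaining crossings.

The examples in \S\ref{limits} show that the hypotheses are needed, and that in
dimension three there may be no injective extremal map. Thurston also proved
that the supremum is almost always attained. We make no claim about that part of
his theorem.

\section{Elementary properties of the target}\label{target}

We use \cite{BH} for the basic geometry of $Y$, and write
$(y|z)_o=\frac12(d(o,y)+d(o,z)-d(y,z))$. The number $\ell_Y(\gamma)$ equals
$\lim d(y,\gamma^jy)/j$. In this section $C$ denotes an absolute constant, which
may change from line to line. We need three known facts.

\begin{itemize}
\item[(Y1)] Suppose a broken geodesic with vertices $y_i$ has
$(y_{i-1}|y_{i+1})_{y_i}\le D$, and its sides have length at least $2D+C$. Then
its length exceeds the distance between its ends by at most $2D+C$ per corner.
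If its sides have length at least $C$ and its angles are at least $\pi-\theta$,
where $\theta\le1$, the excess is at most $C\theta$ per corner.
\item[(Y2)] There is an absolute constant $C_0$ such that, for any isometry
$\alpha$, the set $P_\alpha=\{y: d(y,\alpha y)\le\ell_Y(\alpha)+C_0\}$ satisfies
$$d(y,\alpha y)\ge 2d(y,P_\alpha)+\ell_Y(\alpha)-C\qquad(y\in Y).$$
\item[(Y3)] Any four points satisfy
$$e^{(d(p,q)+d(p',q'))/2}\le
e^{(d(p,q')+d(p',q))/2}+e^{(d(p,p')+d(q,q'))/2}.$$
\end{itemize}

The first is the usual induction on the number of corners. For the second see
\cite[\S2]{Coulon}. The third is the strong hyperbolicity of $\CAT(-1)$ spaces,
due to Nica and \v Spakula \cite{NS}. We also note that the points moved at most
a given distance by two hyperbolic isometries with no common fixed point form a
bounded set.

The next lemma converts a bound on lengths into a bound on an orbit. The idea of
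multiplying by a fixed element goes back to Abels, Margulis and Soifer
\cite{AMS}.

\begin{lemma}[Lengths control orbits]\label{orbits}
If $K\le k<\infty$, then for any $x\in X$ and $y\in Y$,
$$\sup_{\gamma\in\Gamma}\ \bigl(d(y,\gamma y)-k\,d(x,\gamma x)\bigr)<\infty .$$
\end{lemma}

\begin{proof}
Suppose the difference tends to infinity along a sequence $\gamma_j$, and put
$p_j=\gamma_jy$. Fix $\beta\in\Gamma$. Since
$\ell_Y(\beta\gamma_j)\le k\,d(x,\beta\gamma_jx)$, we have
$d(y,\beta p_j)-\ell_Y(\beta\gamma_j)\to\infty$. By (Y1), every isometry
satisfies
$$\ell_Y(\gamma)\ge d(y,\gamma y)-2(\gamma y|\gamma^{-1}y)_y-C.$$
Hence $(\beta p_j|\gamma_j^{-1}y)_y\to\infty$. This holds for $\beta=1$ as well,
so $(\beta p_j|p_j)_y\to\infty$.

If $\beta$ is hyperbolic on $Y$, it follows that the projection of $p_j$ to its
axis leaves every bounded set. A subsequence of $p_j$ then converges to a fixed
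point of $\beta$. Applying this to two hyperbolic elements with no common fixed
point gives a contradiction.
\end{proof}

The second lemma is a substitute for the trace identity in $\mathrm{SL}_2$.

\begin{lemma}[Reversing a loop]\label{reverse}
If $\ell_Y(\alpha\beta)\ge\ell_Y(\alpha)+\ell_Y(\beta)+D$ and $D\ge C$, then
$$\ell_Y(\alpha^{-1}\beta)\ge\ell_Y(\alpha\beta)-Ce^{-D/4}.$$
\end{lemma}

\begin{proof}
For every $y$ we have $\ell_Y(\alpha\beta)\le d(y,\alpha y)+d(y,\beta y)$, so
$d(P_\alpha,P_\beta)\ge D/2-C_0$. Choose $p\in P_\alpha$ and $q\in P_\beta$
realizing this distance to within $1$, and let $y$ be their midpoint. By (Y2),
the segments $[y,\alpha^{\pm1}y]$ pass within $C$ of $p$. They therefore make
angles at most $Ce^{-D/4}$ with $[y,p]$. The same holds for
$[y,\beta^{\pm1}y]$ and $[y,q]$.

The $\alpha^{-1}\beta$-invariant broken geodesic through
$y,\ \alpha^{-1}y,\ \alpha^{-1}\beta y,\dots$ thus has long sides and angles at
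least $\pi-Ce^{-D/4}$. By (Y1),
$\ell_Y(\alpha^{-1}\beta)\ge d(y,\alpha y)+d(y,\beta y)-Ce^{-D/4}$.
\end{proof}

\section{Closed curves and the Lipschitz constant}\label{curves}

The comparison of angles in the next proof is the one used for Kirszbraun's
theorem in \cite{LS} and \cite{GK}. Lemma \ref{orbits} takes the place of
geometric finiteness.

\begin{theorem}[Closed curves suffice]\label{closed}
Suppose $M$ has sectional curvature at least $-1$. If $1\le k<\infty$ and
$K\le k$, there is an equivariant $k$-Lipschitz map $X\to Y$.
\end{theorem}

\begin{proof}
Let $Z\subset X$ be a union of $m$ orbits. The equivariant maps $f:Z\to Y$ form
a copy of $Y^m$. By Lemma \ref{orbits}, each satisfies
\begin{equation}\label{coarse}
d(fz,fz')\le k\,d(z,z')+C_f,
\end{equation}
where $C_f$ is locally bounded in $f$. Modulo $\Gamma$, only finitely many pairs
in $Z$ lie within a given distance. So every $f$ is Lipschitz.

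The maps with a given Lipschitz bound form a bounded closed convex subset of the
complete $\CAT(0)$ space $Y^m$. A decreasing sequence of nonempty sets of this
kind has a common point. Hence the least Lipschitz constant $\lambda$ on $Z$ is
attained. We will show that $\lambda\le k$.

Suppose that $\lambda>k$. Call a pair of distinct points \emph{tight} for $f$ if
$d(fz,fz')=\lambda\,d(z,z')$. By \eqref{coarse}, a $\lambda$-Lipschitz map has a
finite, nonzero number of orbits of tight pairs. Choose such a map $f$ with as
few as possible.

Let $\{z,z_1\}$ be a longest tight pair, and let $z_1,\dots,z_r$ be all the
points that form a tight pair with $z$. Let $u_i$ be the initial vector of a
minimizing geodesic from $z$ to $z_i$. Write $\theta_{ij}$ for the angle between
$u_i$ and $u_j$, and $\theta'_{ij}$ for the angle at $fz$ between $fz_i$ and
$fz_j$.

\begin{lemma}[Tight angles shrink]\label{hinge}
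We have $\theta'_{ij}\le\theta_{ij}$, with equality only if $\theta_{ij}$ is $0$
or $\pi$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{hinge}]
Let $\Delta(a,b,\theta)$ be the third side of a triangle in $\hy^2$ with sides
$a,b$ enclosing the angle $\theta$. It is strictly increasing in $\theta$. With
$a=d(z,z_i)$ and $b=d(z,z_j)$, the $\CAT(-1)$ inequality and Toponogov's theorem
give
$$\Delta(\lambda a,\lambda b,\theta'_{ij})\le d(fz_i,fz_j)
\le\lambda\,\Delta(a,b,\theta_{ij})\le\Delta(\lambda a,\lambda b,\theta_{ij}).$$
The last inequality comes from the map $t\mapsto t/\lambda$ in polar coordinates
on $\hy^2$. Since $\lambda>1$, we have $\sinh(t/\lambda)<(\sinh t)/\lambda$, so
the inequality is strict for $0<\theta_{ij}<\pi$.
\end{proof}

\noindent\emph{Continuation of the proof of Theorem \ref{closed}.}
Let $p$ minimize $Q(p)=\sum p_ip_j\cos\theta'_{ij}$ among probability vectors.
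Then $\sum_jp_j\cos\theta'_{ij}\ge Q(p)$ for every $i$.

Suppose $Q(p)>0$. Move $fz$ a distance $tp_1$ towards $fz_1$, then a distance
$tp_2$ towards $fz_2$, and so on. By the first variation formula and the upper
semicontinuity of angles \cite[II.3.3, II.3.6]{BH}, its distance to any point
within $t$ of $fz_i$ decreases by at least $tQ(p)-o(t)$. Move the rest of the
orbit equivariantly. For small $t$ all tight pairs meeting this orbit become
slack, and by \eqref{coarse} the slack pairs remain slack. This contradicts the
choice of $f$.

Therefore $0\ge Q(p)\ge|\sum p_iu_i|^2$, by Lemma \ref{hinge}. So
$\sum p_iu_i=0$, and on the support of $p$ we have
$\theta'_{ij}=\theta_{ij}\in\{0,\pi\}$. In particular
$\theta'_{ij}=\theta_{ij}=\pi$ for some $i,j$. Now
$$\pi\le\theta'_{1i}+\theta'_{1j}\le\theta_{1i}+\theta_{1j}=\pi ,$$
and the equality case of Lemma \ref{hinge} gives, say, $\theta'_{1i}=\pi$. Thus
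$d(fz_1,fz_i)=\lambda(d(z_1,z)+d(z,z_i))$. The pair $\{z_1,z_i\}$ is then tight
and longer than $\{z,z_1\}$. This contradiction proves that $\lambda\le k$.

Finally, choose points $x_1,x_2,\dots$ in distinct orbits whose union is dense.
For an equivariant $k$-Lipschitz map on the first $m$ orbits, $fx_i$ lies in a
closed ball $B_i$ independent of the map and of $m\ge i$. With a suitably
weighted $\ell^2$ metric, $\prod B_i$ is a bounded complete $\CAT(0)$ space. The
maps that are $k$-Lipschitz on the first $m$ orbits form a decreasing sequence
of nonempty closed convex subsets. A common point extends by continuity to the
required map on $X$.
\end{proof}

\section{A first bound from simple geodesics}\label{first}

From now on $X=\hy^n$. We call a closed geodesic \em{simple}\em\ if it has no
transverse self-intersection, so it may cover an embedded one several times.
This does not affect $K_s$. The letters $c$ and $C$ denote small and large
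positive constants depending only on $n$, unless we say otherwise.

Unit tangent bundles carry the Sasaki metric, and $\pi$ is the projection to the
base. In time $t$ the geodesic flow expands distances by at most $e^{|t|}$.
We use three more standard facts.

\begin{itemize}
\item[(H1)] There is a constant $\mu=\mu(n)\le1$ such that a closed geodesic
which is not simple passes through a point of injectivity radius at least
$\mu/2$. In particular its length is at least $\mu$.
\item[(H2)] For $o,x\in M$, we have
$\inj(x)\ge c\,\Vol B(o,1)\,e^{-(n-1)d(o,x)}$.
\item[(H3)] Consider a bi-infinite \emph{chain} of geodesic segments in $\hy^n$,
each of length at least $a$, where $0<a\le1$. Suppose the final vector of each
segment is within $\delta\le ca$ of the initial vector of the next. Then the
chain is shadowed by a unique geodesic. Corresponding tangent vectors are within
$C\delta e^{-t/2}/a$, where $t$ is the distance along the chain to the nearest
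break. A closed chain in $M$ is shadowed by a closed geodesic.
\end{itemize}

For (H1), let $\mu$ be a Margulis constant \cite[Chapter D]{BP}. If the geodesic
stayed in the thin part, two crossing lifts would lie in one component of its
preimage. The stabilizer of that component is elementary, so it cannot contain
elements with distinct axes. For (H2), volume comparison bounds $\Vol B(x,1)$
below by the right side, while the powers of a shortest loop at $x$ show that
$\Vol B(x,1)\le C\inj(x)$. Fact (H3) is the shadowing lemma for the geodesic
flow.

Our first aim is to show that $K$ is finite when $K_s$ is. At a crossing, a
closed geodesic is a product $\alpha\beta$ of two loops. It can be cut into
$\alpha$ and $\beta$, or reconnected as $\alpha^{-1}\beta$. This surgery is used
in \cite[\S3]{Thurston} and \cite{AHS}. Here we must estimate the length saved,
and if the loop $\alpha$ is very short we must replace it by a power. Put
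$$\ell_+(\gamma)=\max(\ell(\gamma)-\mu/2,\,0).$$

\begin{lemma}[Surgery saves length]\label{surgery}
Suppose $\gamma$ represents a closed geodesic of length $\ell$ which is not
simple. There are a number $s\in[e^{-C\ell},1]$ and a factorization
$\gamma=\alpha\beta$ such that
$$\ell(\alpha^{-1}\beta)\le\ell-cs^6,\qquad
\ell_+(\alpha)+\ell_+(\beta)\le\ell_+(\gamma)-c\,(1+\log(1/s)).$$
\end{lemma}

\begin{proof}
Parametrize the axis $\xi$ of $\gamma$ so that some $\tau\in\Gamma$ takes
$x=\xi(0)$ to $\xi(a)$, where $0<a\le\ell/2$ and $\tau\xi$ is transverse to
$\xi$. Let $v=\xi'(0)$, let $\theta\in(0,\pi)$ be the angle between $\tau v$ and
$\xi'(a)$, and put $s=\cos(\theta/2)$. The displacement $D$ of $\xi(a/2)$ under
$\tau$ satisfies $\sinh(D/2)=s\sinh(a/2)$. By (H1) and (H2),
$D\ge ce^{-(n-1)\ell}$. Since $\ell\ge\mu$, this gives $s\ge e^{-C\ell}$.

We first find a factorization with
\begin{equation}\label{weak}
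\ell(\alpha^{-1}\beta)\le\ell-cs^6,\qquad
\ell_+(\alpha)+\ell_+(\beta)\le\ell_+(\gamma)-cs^6 .
\end{equation}
Let $\sigma\le\mu/4$ be a small constant depending on $n$.

\emph{Suppose $a\ge\sigma s^4$.} Take $\alpha=\tau$. Then
$\ell(\alpha)\le a$ and $\ell(\beta)\le\ell-a$, so the saving in $\ell_+$ is at
least $\min(a,\mu/2)$. The class $\alpha^{-1}\beta$ is represented by a broken
geodesic with sides $a$ and $\ell-a$ and interior angles $\theta$. Cutting one
corner saves at least $cs^2\min(a,1)$. This proves \eqref{weak}.

\emph{Suppose $a<\sigma s^4$.} Let $U$ be the orthogonal map of $T_x\hy^n$ given
by $d\tau$ followed by parallel transport back along $\xi$. Then
$\langle Uv,v\rangle=2s^2-1$. For $ia\le1$, the point $\tau^ix$ has normal
coordinates $a\sum_{h<i}U^hv+O((ia)^2)$ at $x$, and the parallel transport of
$\tau^iv$ to $x$ is $U^iv+O((ia)^2)$. We claim that
\begin{equation}\label{gain}
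\ell-\ell(\tau^{-i}\gamma)\ge
a\sum_{0\le h<i}\langle U^hv,v\rangle+c\,|U^iv-v|^2-C(ia)^2 .
\end{equation}

Indeed, put $\rho=\mu/2$. Start at the point with normal coordinates $p$, where
$|p|\le1$, and go a distance $\rho$ in the direction parallel to a unit vector
$-u$. Let $F(p,u)$ be the distance from there to $\xi(\rho)$. Then
$F(0,u)\le2\rho-c|u-v|^2$. The function $F$ is Lipschitz, and is smooth near
$(0,v)$, where its gradient in $p$ is $-v$. Hence
$$F(p,u)\le F(0,u)-\langle p,v\rangle+C|p|\,|u-v|+C|p|^2 .$$
Absorb the mixed term in the two squares. Then \eqref{gain} follows from
$$\ell(\tau^{-i}\gamma)\le d(\tau^i\xi(-\rho),\gamma\xi(-\rho))
\le d(\tau^i\xi(-\rho),\xi(\rho))+\ell-2\rho .$$

Put $e_h=|U^{2h}v-v|$, and let $J$ be the first index with $e_J\ge s^2/2$ or
$Ja\ge\sigma s^4$. Then $Ja<2\sigma s^4$. For $h<J$,
$$\langle U^{2h}v,v\rangle\ge\tfrac12,\qquad
\langle U^{2h}v+U^{2h+1}v,v\rangle\ge2s^2-2e_h\ge s^2 .$$
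So for $i\le2J$ the sum in \eqref{gain} is at least $is^2/2$. If $\sigma$ is
small enough, we obtain
\begin{equation}\label{gain2}
\ell-\ell(\tau^{-i}\gamma)\ge ias^2/4+c\,|U^iv-v|^2\qquad(i\le2J).
\end{equation}
There is an \emph{odd} $j\le J$ with $e_j\ge s^2/4$ or $ja\ge\sigma s^4/2$.
Indeed $e_J\le e_{J-1}+e_1$, so one of $J$, $J-1$ and $1$ will do. Take
$\alpha=\tau^j$, so that $\ell_+(\alpha)=0$. Since $|U^jv-v|\ge e_j/2$, the cases
$i=j$ and $i=2j$ of \eqref{gain2} give \eqref{weak}.

It remains to improve the second inequality of \eqref{weak} when $s$ is smaller
than a constant, and hence $\ell$ is large. In both cases $\beta$ is represented
by an arc of $\gamma$ whose final vector is within $Cs$ of the \emph{negative}
of its initial vector. In the first case the arc has length $b=\ell-a$. In the
second it has length $b=\ell$, and the assertion holds because
$|U^jv+v|\le e_{(j-1)/2}+2s\le3s$. Removing a length $t$ from each end gives
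$$\ell(\beta)\le b-2t+Cse^t\qquad(2t\le b).$$
Take $t=c\log(1/s)$, with $c\le1/2$ so small that $t\le\ell/8$. For small $s$ we
get $\ell(\beta)\le b-t$ and $b-t\ge\mu/2$. Since $\ell_+(\alpha)\le\ell-b$, the
saving in $\ell_+$ is at least $t$.
\end{proof}

\begin{proposition}[$K$ is finite]\label{finite}
If $K_s<\infty$, then $K<\infty$.
\end{proposition}

\begin{proof}
Put $k=K_s$. We show that for a large $\lambda\ge k$, depending on $n$ and $k$,
\begin{equation}\label{induct}
\ell_Y(\gamma)\le\lambda\,\ell_+(\gamma)+k\mu/2\qquad(\gamma\in\Gamma).
\end{equation}
Applied to high powers, this gives $K\le\lambda$.

A counterexample to \eqref{induct} represents a closed geodesic which is not
simple. On any bounded range of lengths, the savings in Lemma \ref{surgery} are
bounded below. So if we choose a counterexample $\gamma$ of nearly least length,
then $\alpha$, $\beta$ and $\alpha^{-1}\beta$ satisfy \eqref{induct}. For large
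$\lambda$, Lemma \ref{reverse} applies with
$D=c\lambda(1+\log(1/s))-k\mu/2$, and yields
$$c\lambda s^6\le\ell_Y(\gamma)-\ell_Y(\alpha^{-1}\beta)
\le Ce^{k\mu/8}(s/e)^{c\lambda/4}.$$
If $\lambda$ is large, this is false for every $s\in(0,1]$.
\end{proof}

\section{Taut lines}\label{taut}

In this section we assume $1<K<\infty$, and constants may depend on $K$ as well
as $n$. The ratio $K$ may be approached only far out in $M$, so we cannot expect
a maximally stretched lamination. We construct an approximate one.

Say that $\Lambda\subset T^1M$ has \emph{size $R$} if it is nonempty, compact
and invariant under the geodesic flow, $\pi\Lambda$ lies in a ball of radius
$R$, and the injectivity radius is at least $e^{-R}$ within distance $1$ of
$\pi\Lambda$. The distance between tangent lines is
$$\bar d(v,w)=\min(d(v,w),d(v,-w)).$$

\begin{proposition}[Almost a lamination]\label{almost}
There is $A=A(n,K)$ with the following property. Given $N\ge1$ and $K_0<K$,
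there is $\nu>0$ such that, for arbitrarily large $R$, some set $\Lambda$ of
size $R$ satisfies:
\begin{itemize}
\item[(a)] $\bar d(v,w)\le A\,d(\pi v,\pi w)+e^{-NR}$ for all $v,w$ in the lift
of $\Lambda$ to $T^1\hy^n$;
\item[(b)] a closed geodesic $\gamma$ whose tangent lines are all within $\nu$
of $\Lambda$ has $\ell_Y(\gamma)\ge K_0\,\ell(\gamma)$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\lambda=\sqrt K$. Fix a small $\eta>0$ with
$Ke^{-\eta}>\max(K_0,\lambda)$; it will be restricted further in terms of $n$,
$K$ and $N$. Choose a closed geodesic $\gamma_0$ whose ratio of lengths is at
least $Ke^{-\eta}$, and a ball $B(o,R_0-1)$ containing it. Averaging
$\max(d(o,\cdot)-R_0,0)$ in $\hy^n$ against a smooth radial kernel of radius $1$
gives a function $h\ge0$ on $M$. It vanishes on $\gamma_0$, differs from the
original function by at most $1$, and satisfies $|\nabla h|,|\nabla^2h|\le C$.

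Let $g$ be the hyperbolic metric, and for small $\eps>0$ put
$$\psi=\eps h,\qquad g'=e^{2\psi}g .$$
The metric $g'$ is complete, with negative curvature at least $-1-C\eps$. Its
constant $K'$, defined as $K$ was, satisfies $Ke^{-\eta}\le K'\le K$. Apply
Theorem \ref{closed} to $g$ and to $\lambda^2g'$. We get equivariant maps $f$
and $f'$, the first $K$-Lipschitz for $g$ and the second $K'$-Lipschitz for
$g'$. A \emph{taut line} is a complete $g'$-geodesic along which $f'$ multiplies
$g'$-distances by exactly $K'$.

\begin{lemma}[A taut line stays near]\label{near}
For all small $\eps$ there is a taut line on which $\psi\le C\sqrt\eta$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{near}]
Take closed $g'$-geodesics with ratios $k_j\to K'$, and let $\omega_j$ be the
invariant probability measures they carry on the $g'$-unit tangent bundle of
$M$. Write $\xi$ for the lifted $g'$-geodesic through a vector. For every $T>0$,
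subadditivity gives
$$\int\bigl(K'T-d(f'\xi(0),f'\xi(T))\bigr)\,d\omega_j\le(K'-k_j)T,$$
and the integrand is nonnegative. Also $\int e^{-\psi}d\omega_j$ is the
$g$-length of the curve divided by its $g'$-length, so it is at least $k_j/K$.

As $e^{-\psi}$ vanishes at infinity, a vague limit $\omega$ satisfies
$\int e^{-\psi}d\omega\ge e^{-\eta}$. It is invariant, has mass at most $1$, and
is supported on taut lines. So $\omega\{\psi\le\eta\}>0$. By Poincar\'e
recurrence, some taut line meets $\{\psi\le\eta\}$ at arbitrarily large positive
and negative times.

The function $d(f,f')$ descends to $M$. Its value at $o$ is bounded as
$\eps\to0$, because the action is nonelementary. The set $\{\psi\le\eta\}$ lies
within $R_0+1+\eta/\eps$ of $o$, so $d(f,f')\le C\eta/\eps$ there for small
$\eps$. Consider an excursion of our line into $\{\psi>\eta\}$, of $g$-length
$S$. Comparing the images of its ends under $f'$ and $f$ gives
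$$K\int_0^Se^{\psi-\eta}\,ds\le K'\int_0^Se^\psi\,ds\le KS+C\eta/\eps .$$
Thus $\int_0^S(\psi-\eta)\,ds\le C\eta/\eps$. If $\psi$ reaches $\eta+H$, this
integral is at least $cH^2/\eps$. Hence $H\le C\sqrt\eta$.
\end{proof}

We take $\eta$ small enough that $C\sqrt\eta\le1$. A $g'$-geodesic has
hyperbolic geodesic curvature at most $C\eps$. Its tangent directions therefore
stay within $C\eps$ of those of a hyperbolic geodesic, its \emph{shadow}. The
next lemma is modeled on Mather's graph theorem \cite{Mather}. It matters that
it reaches angles exponentially smaller than the error $\eps$ of the shadowing.

\begin{lemma}[Shadows do not cross]\label{nocross}
There is $\sigma=\sigma(n,K)>0$ with the following property. Let $v,w$ be
tangent to the shadows of two taut lines on which $\psi\le1$, and put
$\theta=\bar d(v,w)$. If $\eps\le\sigma$ and $\theta\ge e^{-\sigma/\eps}$, then
$d(\pi v,\pi w)\ge\sigma\theta$.
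\end{lemma}

\begin{proof}[Proof of Lemma \ref{nocross}]
Let $d'$ be $K'$ times the $g'$-distance. For $p,q$ on one taut line and $p',q'$
on the other, (Y3) gives
\begin{equation}\label{ptolemy}
e^{(d'(p,q)+d'(p',q'))/2}\le
e^{(d'(p,q')+d'(p',q))/2}+e^{(d'(p,p')+d'(q,q'))/2}.
\end{equation}
Apart from this we use only $\lambda\le K'\le K$ and the bounds on $\psi$ and
its derivatives. If no uniform $\sigma$ exists, there is a sequence of such
configurations in $\hy^n$ along which
$$\eps\to0,\qquad\eps\log(1/\theta)\to0,\qquad d(\pi v,\pi w)=o(\theta).$$
Since $\theta\le d(\pi v,\pi w)+\pi$, we may assume that $\theta$ converges. We
may also assume that $K'e^{\psi(\pi v)}\to k\ge\lambda$.

Suppose first that $\theta\to\theta_0>0$. Up to isometries of $\hy^n$, the lines
converge to geodesics crossing at an angle $\theta_0\le\pi/2$, and $d'\to kd$ on
compact sets. Apply \eqref{ptolemy} to the four points at distance $T$ from the
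crossing, and let $T\to\infty$. We get
$1\le\cos^{2k}(\theta_0/2)+\sin^{2k}(\theta_0/2)$, which is false since $k>1$.

Now suppose $\theta\to0$. Choose $r\to0$ so slowly that
\begin{equation}\label{slow}
\eps=o(r),\qquad\theta^{\lambda-1}=o(r^\lambda),
\end{equation}
and put $T=\log(r/\theta)\to\infty$. Take Fermi coordinates
$(t,z)\in\reals\times\reals^{n-1}$ about the first shadow, with origin $\pi v$.
Over $[-T,T]$ the second shadow is the graph of a function $\zeta$ with
$$\zeta(0)=o(\theta),\qquad\zeta'(0)=\theta\mathbf e+o(\theta),\qquad
|\zeta|+|\zeta'|\le C\theta e^{|t|},$$
where $\mathbf e$ is a unit vector. The taut lines are graphs of functions $z_1$
and $z_2$, within $C\eps$ of $0$ and $\zeta$ in the $C^1$ norm.

For either $g$ or $g'$, the equation for a graph to be a geodesic has the form
$z''=z+G(t,z,z')$. Near the axis, the derivatives of $G$ in $(z,z')$ are bounded
by $C(\eps+|z|+|z'|)$. So both $y=\zeta$ and $y=z_2-z_1$ satisfy
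$$|y''-y|\le b(t)\,(|y|+|y'|),\qquad b(t)=C(\eps+\theta e^{|t|}),$$
and $\int_{-T}^Tb\le C(\eps T+r)\to0$.

Put $u_\pm=y\pm y'$ and $Q=\max e^{-|t|}(|u_+|+|u_-|)$. Variation of constants
gives
$$\bigl|u_\pm(t)-e^{\pm t-T}u_\pm(\pm T)\bigr|\le e^{|t|}\,Q\int_{-T}^Tb .$$
As $u_\pm(\pm T)=O(r)$, it follows that $Q=O(\theta)$, and then that
$u_\pm(0)=e^{-T}u_\pm(\pm T)+o(\theta)$. For our two choices of $y$, the values
$u_\pm(\pm T)$ differ by $O(\eps)=o(r)$. So their data at $t=0$ agree up to
$o(\theta)$, and
$$y:=z_2-z_1=\theta\,\mathbf e\sinh t+o(\theta)\quad\text{in }C^1[-1,1].$$

The taut lines thus nearly cross, and we can save length by exchanging them.
Let $\mathcal L(z)$ be the $d'$-length of a graph over $[-1,1]$, and let
$z_0=(z_1+z_2)/2$. Along graphs that tend to the axis in $C^1$, the Hessian of
the integrand of $\mathcal L$ in $(z,z')$ tends to $k$ times the identity. So
for any $u=O(\theta)$ in $C^1[-1,1]$,
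$$\mathcal L(z_0+\tfrac u2)+\mathcal L(z_0-\tfrac u2)-2\mathcal L(z_0)
=\frac k4\int_{-1}^1(|u|^2+|u'|^2)\,dt+o(\theta^2).$$
Compare $u=y$ with a function
$\tilde y=\theta\,\mathbf e\tanh1\cosh t+o(\theta)$ chosen so that
$\tilde y(\pm1)=\pm y(\pm1)$. To leading order the integrals are
$\theta^2\sinh2$ and $\theta^2\tanh^21\,\sinh2$. The graphs $z_0\pm\tilde y/2$
lead from each taut line to the other, and together they save at least
$c\theta^2$.

Apply \eqref{ptolemy} with $p,p'$ over $-T$ and $q,q'$ over $T$. The distances
$d'(p,q)$ and $d'(p',q')$ are at least $2\lambda T$, while $d'(p,p')$ and
$d'(q,q')$ are bounded. Hence $1\le e^{-c\theta^2}+Ce^{-2\lambda T}$. This gives
$\theta^2\le C(\theta/r)^{2\lambda}$, contrary to \eqref{slow}.
\end{proof}

\noindent\emph{Continuation of the proof of Proposition \ref{almost}.}
Let $\Lambda\subset T^1M$ consist of the vectors tangent to shadows of the taut
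lines in Lemma \ref{near}. By that lemma and (H2), it has size
$R=C_1\sqrt\eta/\eps$ for small $\eps$, where $C_1=C_1(n,K)$. If $\eta$ is chosen
with $NC_1\sqrt\eta\le\sigma$, then $e^{-\sigma/\eps}\le e^{-NR}$, and Lemma
\ref{nocross} gives (a) with $A=1/\sigma$.

For (b), take $T$ large and $\nu=e^{-T}/2$. Mark points $x_i$ at intervals $T$
along the axis of $\gamma$. Each segment $[x_{i-1},x_{i+1}]$ stays within
distance $1$ of a taut line on which $\psi\le1$. So the broken geodesic through
the points $f'x_i$ has sides of length at least $K'T-C$, and Gromov products at
most $C$ at its corners. By (Y1),
$\ell_Y(\gamma)/\ell(\gamma)\ge Ke^{-\eta}-C/T$. This exceeds $K_0$ for a value
of $T$ independent of $\eps$. Letting $\eps\to0$ makes $R$ arbitrarily large.
\end{proof}

\section{Closing up an invariant set}\label{closing}

We next look for a closed geodesic that is much closer to $\Lambda$ than it is
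to itself. Such orbits are familiar in ergodic optimization
\cite{Contreras,HLMXZ}. One starts from a short orbit near $\Lambda$, provided
by Bressaud and Quas \cite{BQ}, and repeatedly cuts it in half. We need to know
at what scale the process succeeds, so we use an entropy version of the counting
argument in \cite{BQ}. Constants again depend only on $n$.

\begin{lemma}[Short cycles]\label{cycles}
Let $W_1,W_2$ be random variables with the same distribution on a finite set,
and with mutual information $I$. Draw an edge from $w$ to $w'$ when
$(W_1,W_2)=(w,w')$ has positive probability. This graph has a directed cycle of
length at most $e^{I+1}+1$.
\end{lemma}

\begin{proof}
Suppose there is no cycle of length at most $j$. Extend the pair to a stationary
Markov chain $W_1,\dots,W_j$. Its entropy is $jH-(j-1)I$, where $H$ is the
entropy of $W_1$. The $j$ values are distinct and span an acyclic subgraph, so
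their order is determined by the set they form. An independent uniform shuffle
therefore increases the entropy by $\log j!$. Each term of the shuffled sequence
has entropy $H$, so the total is at most $jH$. Hence $\log j!\le(j-1)I$, and
$j\le e^{I+1}$.
\end{proof}

\begin{proposition}[Closing with a gap]\label{gap}
For every $B\ge1$ there is $N=N(n,B)$ such that, if $R$ is large in terms of $n$
and $B$ and $\Lambda$ has size $R$, one of the following holds.
\begin{itemize}
\item[(a)] Some simple closed geodesic has all its tangent vectors within
$e^{-R}$ of $\Lambda$.
\item[(b)] For some $\delta\in[e^{-NR},e^{-3R}]$, an oriented primitive closed
geodesic has all its tangent vectors within $\delta$ of $\Lambda$, and tangent
vectors to distinct lifts of it are at least $B\delta$ apart.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose both fail. Let $P(\delta)$ be the least length of a closed geodesic
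whose tangent vectors are within $\delta$ of $\Lambda$, or $\infty$ if there is
none. By (H1), $P(\delta)\ge\mu$ for $\delta\le e^{-R}$.

Let $\delta\in[e^{-NR},e^{-3R}]$, and let $\gamma$ realize $P(\delta)$. Since (b)
fails, an arc of $\gamma$ of length $a\le P(\delta)/2$ closes up to an essential
loop, with a jump of less than $B\delta$ in its tangent vector. The bound on the
injectivity radius gives $a\ge e^{-R}$. By (H3) we obtain a closed geodesic of
length at most $a+B\delta$, within $CB\delta/\min(a,1)\le e^{-R}$ of $\Lambda$.
Its length is at least $\mu$, so in fact $a\ge\mu/2$. Therefore
$P(CB\delta)\le\frac23P(\delta)$. Iterating, we find $\kappa=\kappa(n,B)>0$ such
that
\begin{equation}\label{long}
P(e^{-t})\ge e^{\kappa t}\qquad(6R\le t\le NR).
\end{equation}

Partition $\Lambda$ into the Voronoi cells of a maximal $e^{-2R}$-separated
subset. There are at most $e^{CR}$ cells, and the time-one image of a cell meets
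at most $C$ cells. The \emph{$m$-word} of a vector lists the cells it visits at
times $0,\dots,m-1$. Fix an invariant probability measure on $\Lambda$, and let
$H(m)$ be the entropy of the $m$-word. Then $H(m)\le Cm$ for $m\ge R$. The mutual
information $I(m)$ of two consecutive $m$-words satisfies
$$\frac{I(m)}{2m}=\frac{H(m)}m-\frac{H(2m)}{2m}.$$
Sum this over $m=2^i\lceil18R\rceil$ for $0\le i<J=\lceil12C/\kappa\rceil$. For
one of these $m$ we get $I(m)\le\kappa m/6$. Put $N=7\cdot2^J$, so that
$6R\le m/3\le NR$.

By Lemma \ref{cycles} there is a cycle of at most $Ce^{\kappa m/6}$ words of
length $m$ in which each consecutive pair is read along an orbit in $\Lambda$.
The cells are much smaller than the injectivity radius. So two orbits with the
same $m$-word have lifts that stay close throughout that word, and after a small
shift of time they are within $Ce^{-m/2}$ at its middle. Follow each orbit from
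the middle of its first word to the middle of its second, and apply (H3). For
large $R$ this gives
$$P(e^{-m/3})\le Cm\,e^{\kappa m/6},$$
which contradicts \eqref{long}.
\end{proof}

\section{The maximal ratio is approached by simple geodesics}\label{uncrossing}

The geodesic in Proposition \ref{gap}(b) keeps away from strands of itself that
run in the same direction. It may still cross a strand running in nearly the
opposite direction. But of any three nearly parallel strands, two run the same
way. So the close encounters occur in isolated pairs, and we can reconnect them
independently.

\begin{proposition}[Uncrossing]\label{uncross}
For every $A\ge1$ there are $B$ and $\delta_0$, depending on $n$ and $A$, with
the following property. Let $0<\delta\le\delta_0$, and let $\gamma$ be an
oriented primitive closed geodesic such that
\begin{itemize}
\item[(i)] the injectivity radius along $\gamma$ is at least $B\delta$, and
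tangent vectors to distinct lifts are at least $B\delta$ apart;
\item[(ii)] $\bar d(v,w)\le A\,(d(\pi v,\pi w)+\delta)$ for all $v,w$ tangent to
lifts of $\gamma$.
\end{itemize}
Then some simple closed geodesic has all its tangent lines within $B\delta$ of
those of $\gamma$.
\end{proposition}

\begin{proof}
Take $b$ large in terms of $n$ and $A$, then $S$ large in terms of $b$, and put
$B=3b^2e^S$. We first observe:
\begin{itemize}
\item[($*$)] If two different lifts $\xi_1,\xi_2\ne\xi$ have tangent lines within
$b^2\delta$ of those of a lift $\xi$ at points $p_1,p_2\in\xi$, then
$d(p_1,p_2)>S$.
\end{itemize}
Otherwise both would have tangent lines within $B\delta/3$ of that of $\xi$ at
$p_1$, and two of the three oriented vectors would violate (i).

A \emph{link} is a pair of distinct lifts whose tangent lines come within
$b\delta$ of each other. For each link, mark a point on each of the two lifts
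where this happens. The stabilizer of a link is trivial, so the marks can be
chosen equivariantly. By ($*$), marks on one lift are more than $S$ apart.

Cut $\gamma$ at its finitely many marks. At each link, the four ends can be
joined in two ways with jumps at most $b\delta$: as they were, or with the two
strands exchanged. Every set of choices gives a finite family of closed chains,
and hence by (H3) a family of closed geodesics. Their tangent vectors are within
$Cb\delta$ of those of the chains. At distance at least $S/2$ from the marks,
they are within $Cb\delta e^{-S/4}\le\delta$. Make the choices so that the total
length of the geodesics is least. We claim that there is no transverse
intersection in this family. Any of its members then proves the proposition.

Suppose that lifts of two of these geodesics cross at $x$. They shadow two
distinct chains in $\hy^n$. Let $v_1,v_2$ be the vectors of these chains that
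correspond to $x$, and let $\xi_1,\xi_2$ be the lifts of $\gamma$ to which they
are tangent. By (ii),
$$\bar d(v_1,v_2)\le A(2Cb+1)\delta\le b^2\delta .$$
We show that the two chains pass through a common link.

Suppose first that one of the vectors, say $v_1$, is within $S/2$ of a mark on
its lift, belonging to a link $\{\xi_1,\xi\}$. By ($*$), $\xi_2$ is $\xi_1$ or
$\xi$. Both vectors then lie on arcs adjacent to the marks of this link, as
required.

Otherwise $d(\pi v_1,\pi v_2)\le2\delta$, so
$\bar d(v_1,v_2)\le3A\delta\le b\delta$. The chains are distinct, so
$\xi_1\ne\xi_2$, and $\{\xi_1,\xi_2\}$ is a link. By convexity, the tangent lines
of $\xi_1$ and $\xi_2$ stay within $Cb\delta\le b^2\delta$ of each other from $x$
to the marks of this link. By ($*$) no other mark intervenes, so again both
chains pass through the link.

In either case the chains stay within $Cb^2\delta<B\delta$ of each other between
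the link and $x$. Change the choice at this link, and slide the place of
reconnection along the two strands to $x$. By (i), the two cut points never
coincide in the family of closed chains, so the sliding does not alter the
resulting free homotopy classes. The new family is therefore homotopic to the
one obtained by cutting and reconnecting the geodesics at $x$. That family has
the same total length as before, and it has corners. Straightening it reduces
the total length, a contradiction.
\end{proof}

We can now prove the result announced in the introduction.

\begin{theorem}[Simple geodesics suffice]\label{main}
Let $M=\hy^n/\Gamma$ be any complete hyperbolic manifold, $n\ge2$, and let
$\Gamma$ have a nonelementary isometric action on a complete $\CAT(-1)$ space
$Y$. For $1\le k<\infty$ the following are equivalent.
\begin{itemize}
\item[(a)] There is an equivariant $k$-Lipschitz map $\hy^n\to Y$.
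\item[(b)] $\ell_Y(\gamma)\le k\,\ell(\gamma)$ for every $\gamma\in\Gamma$.
\item[(c)] $\ell_Y(\gamma)\le k\,\ell(\gamma)$ for every simple closed geodesic
$\gamma$, and $\ell_Y(\gamma)=0$ for every parabolic $\gamma\in\Gamma$.
\end{itemize}
In particular $K_s=K=L$ whenever $L>1$.
\end{theorem}

\begin{proof}
Clearly (a) implies (b), and (b) implies (c). By Theorem \ref{closed}, (b)
implies (a). Assume (c), and suppose that $K>k$. By Proposition \ref{finite},
$K$ is finite.

Take $A$ from Proposition \ref{almost}, then $B$ and $\delta_0$ from Proposition
\ref{uncross} for the constant $2A+3$, and then $N$ from Proposition \ref{gap}.
Apply Proposition \ref{almost} with this $N$ and with $k<K_0<K$. We obtain $\nu$,
and a set $\Lambda$ whose size $R$ is as large as we wish. It is enough to find
a simple closed geodesic with tangent lines within $\nu$ of $\Lambda$, since its
ratio would be at least $K_0$.

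In case (a) of Proposition \ref{gap} we have one already. In case (b) we have a
closed geodesic within $\delta$ of $\Lambda$, where
$e^{-NR}\le\delta\le e^{-3R}$. For large $R$ it satisfies hypothesis (i) of
Proposition \ref{uncross}. By Proposition \ref{almost}(a), the tangent vectors
of its lifts satisfy
$$\bar d(v,w)\le A\,(d(\pi v,\pi w)+2\delta)+2\delta+e^{-NR}
\le(2A+3)(d(\pi v,\pi w)+\delta),$$
which is (ii). So there is a simple closed geodesic with tangent lines within
$(B+1)e^{-3R}<\nu$ of $\Lambda$.
\end{proof}

If $Y$ is a complete $\reals$-tree, its metric can be rescaled freely. In that
case $K_s=K=L$ with no restriction on $L$.

\section{Limits of the theorem}\label{limits}

The theorem fails for every $k\in(0,1)$. Let $M$ be the complete hyperbolic pair
of pants whose three boundary geodesics have length $a$, and let the target be
the one with lengths $ka$. Then $K_s=k$. The length of a figure eight geodesic
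in $M$ is given by $\cosh(\ell/2)=2\cosh^2(a/2)+\cosh(a/2)$, so its ratio tends
to $1$ as $a\to0$. Thus (c) does not imply (b). Examples with $K<L<1$ are given
in \cite[\S10]{GK}.

The condition on parabolics cannot be dropped. The thrice-punctured sphere has
no simple closed geodesic, and it has no Lipschitz homotopy equivalence to a
pair of pants with funnels.

The action must be nonelementary. Let $M$ be an infinite cyclic cover of a
closed hyperbolic surface of genus two, with deck transformation $T$. Inside one
fundamental domain, choose a loop $\gamma_0$ based at a point $x$ and a compactly
supported closed $1$-form $\omega$ with period $1$ on $\gamma_0$. For $b>0$, let
$\Gamma$ act on the upper half-plane by horizontal translations, through the
periods of $\sum_je^{bj}T^j_*\omega$. Then $K=0$. The height of an equivariant
Lipschitz map is a function on $M$, and the loop $T^j\gamma_0$ forces its value
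at $T^jx$ to be at least a constant times $e^{bj}$. Hence $L\ge b/d(x,Tx)$, which
can be as large as we like.

Finally, Thurston's extremal maps are homeomorphisms, and this cannot be
arranged in dimension three. Let $M'$ be the quotient of $\hy^3$ by the Fuchsian
group of a one-holed torus, with standard generators $\alpha$ and $\beta$. Let
$M$ be the quotient by the Fuchsian group of a pair of pants whose boundary
geodesics $\alpha$, $\beta$ and $\alpha\beta$ are half as long as in $M'$. Both
are open handlebodies of genus two, and the identification of their groups is
induced by a diffeomorphism. The three boundary curves are the only primitive
simple closed geodesics of $M$, so $L=2$ by Theorem \ref{main}. A $2$-Lipschitz
map in this homotopy class must take the geodesics $\alpha$ and $\beta$ of $M$
onto those of $M'$. They are disjoint in $M$ and they meet in $M'$, so no
extremal map is injective.

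\end{document}
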